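# The KPZ equation from gradient exclusion processes with deterministic initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the height function of every weakly asymmetric nearest-neighbour gradient exclusion process on the circle, with positive rates and Bernoulli equilibria, converges to the KPZ equation from arbitrary continuous initial data. The initial configuration may be deterministic. Both the symmetric and the antisymmetric rates may depend on the configuration at leading order. No attractiveness, duality or bound on the initial entropy is assumed. The main step shows that the law of the process becomes contiguous to equilibrium at every positive macroscopic time.

## 1. Introduction

### 1.1 The model

For a local function $u$ on $\{0,1\}^{\mathbb Z}$, let $u_x$ be its translate by $x$, and let $\tilde u(m)$ be its mean under the Bernoulli product measure of density $m$.

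Fix local functions $\alpha>0$ and $\beta$ that do not depend on $\eta_0,\eta_1$ and satisfy the gradient condition
$$\alpha\,(\eta_1-\eta_0)=g_1-g_0,\qquad \beta\,(\eta_1-\eta_0)=\bar g_1-\bar g_0 \tag{1.1}$$
for some local functions $g,\bar g$. An example is $\alpha=1+a(\eta_{-1}+\eta_2)$ and $\beta=b+b'(\eta_{-1}+\eta_2)$, with $a>-1/2$. Put
$$\chi(m)=m(1-m),\qquad D(m)=\tilde\alpha(m),\qquad j(m)=2\chi(m)\tilde\beta(m).$$

Place $n\rho_n$ particles on $\mathbb Z_n=\mathbb Z/n\mathbb Z$, where $\rho_n\to\rho_*\in(0,1)$. A height function is a map $H:\mathbb Z_n\to\mathbb R$ such that
$$\eta_x:=H(x)-H(x-1)+\rho_n\in\{0,1\}.$$
Let $H^x$ be obtained by adding $\eta_{x+1}-\eta_x$ to $H(x)$. This exchanges $\eta_x$ and $\eta_{x+1}$. Write $\nabla_xG(H)=G(H^x)-G(H)$. For large $n$, let $H_t$ be the Markov process with generator
$$\mathcal L=n^2\sum_{x\in\mathbb Z_n}\big[\alpha_x+n^{-1/2}\beta_x(\eta_{x+1}-\eta_x)\big]\nabla_x ,$$
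and let $\eta(t)$ be its particle configuration. Interpolate $H_t$ linearly and set, for $y\in\mathbb T=\mathbb R/\mathbb Z$,
$$h^n(t,y)=n^{-1/2}H_t\big(ny-n^{3/2}j'(\rho_n)t\big)-nj(\rho_n)t .$$

### 1.2 Results

**Theorem 1.** Let the initial height functions be deterministic, and suppose $h^n(0,\cdot)\to h_0$ uniformly for some $h_0\in C(\mathbb T)$. Put $D_*=D(\rho_*)$, $\chi_*=\chi(\rho_*)$ and $\theta=j''(\rho_*)/(2D_*)$. For every $T$, the process $h^n$ converges in law in the Skorokhod space $\mathcal D([0,T];C(\mathbb T))$ to a continuous process $h$, described as follows in terms of a space-time white noise $\xi$.

If $\theta\ne0$, then $h=\theta^{-1}\log Z+D_*\theta^3\chi_*^2\,t/12$, where
$$\partial_tZ=D_*\partial_y^2Z+\theta\sqrt{2\chi_*D_*}\,Z\xi,\qquad Z(0)=e^{\theta h_0}.$$
Thus, up to the displayed constant drift, $h$ is the Cole–Hopf solution of
$$\partial_th=D_*\partial_y^2h+\tfrac12j''(\rho_*)(\partial_yh)^2+\sqrt{2\chi_*D_*}\,\xi .$$

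If $\theta=0$, then $\partial_th=D_*\partial_y^2h+\sqrt{2\chi_*D_*}\,\xi$ with $h(0)=h_0$.

This covers the flat configuration $1010\ldots$, whose entropy relative to equilibrium is of order $n$. Random initial data converging in law in $C(\mathbb T)$ follow by conditioning.

Let $\nu$ be the uniform measure on configurations with $n\rho_n$ particles.

**Theorem 2.** There is a constant $C$ with the following property. For every $M$ there are $t_0>0$ and $n_0$ such that, if $n\ge n_0$ and $\operatorname{osc}h^n(0,\cdot)\le M$, then
$$\mathbb P(\eta(s)\in S)\le \exp(3t^{-5/4})\,\nu(S)+Ct^{1/8}$$
for all $0<t\le t_0$, all $s\ge t$ and all sets $S$ of configurations.

### 1.3 Previous results

**Near equilibrium.** Gonçalves and Jara [7] showed that stationary gradient speed-change processes have energy solutions as limit points. Gonçalves, Jara and Sethuraman [8] allowed initial laws of bounded relative entropy. Gubinelli and Perkowski [10] proved uniqueness of energy solutions. They identified the restriction on initial data as the main limitation of the martingale approach, and called initial conditions beyond small relative entropy "a completely open problem".

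**Deterministic data.** Convergence was known for constant $\alpha,\beta$ by Bertini and Giacomin [2]; see also Huang, Matetski and Weber [12]. Dembo and Tsai [5] and Yang [19] treated longer jumps with configuration-independent rates. Yang [20, 21] treated Hölder initial data with $\alpha$ constant and $\beta$ equal to a constant plus $n^{-1/2}$ times a local function. In [21] that perturbation need not be gradient. Configuration-dependent symmetric rates are deferred to future work in [20].

**Nonlinear diffusivity.** Yang [22, 23] derived KPZ equations from Ginzburg–Landau diffusions whose initial law has relative entropy, or density, bounded by a small power of $n$. For reversible systems the limit is linear. Chang and Yau [3] treated Ginzburg–Landau diffusions with entropy $O(n)$. Landim and Sethuraman [15] recently treated the present model with $\beta=0$, around smooth density profiles in dimension $d\le3$, assuming entropy $o(n^{d/2})$.

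Theorem 1 removes the entropy assumption for the whole class (1.1) on the circle. To my knowledge, it is the first KPZ limit from general deterministic configurations for exclusion processes with nonconstant $\alpha$ or $\beta$. The infinite line, narrow-wedge data and non-gradient rates are not treated here.

### 1.4 The idea

Chen and Zhao [4], building on [1], identify a stochastic Burgers limit with boundary in two separate steps. They prove the martingale problem only for test functions that vanish to all orders at the boundary, using a dyadic second-order Boltzmann–Gibbs principle. They then recover the boundary condition from a trace estimate.

We apply this division to the boundary $t=0$. The difficulty is that no equilibrium estimate is available at first, even for $t>0$. We obtain the interior estimate and the trace together from two facts.

* **A maximum principle.** Suppose the density relative to $\nu$ is at most $\exp(t^{-5/4})$. Then, during a time $t$, the uniform distance from the height to a smooth function increases by at most a power of $t$, with high probability.
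* **Entropy smoothing.** Suppose the height stays bounded during $[t,2t]$. Then, off a small event, the density bound improves to $\exp((2t)^{-5/4})$.

The density bound is trivial at microscopic times, and the errors are summable over dyadic $t$.

The dyadic replacement scheme originates in [7]. Logarithmic Sobolev inequalities are used for non-equilibrium replacement in [3, 15, 20]. The coarse-graining in Section 6 is in the spirit of [9]. Exponential test functions and De Giorgi level sets are borrowed from the theory of quasilinear parabolic equations.

## 2. Notation and standard tools

Write $\rho=\rho_n$ and $h=h^n$. The functions $D,\chi,j$ and their derivatives are evaluated at $\rho$ when no argument is shown. Constants $c,C>0$ depend only on the model and $\rho_*$ unless stated otherwise, and $n$ is large. Choose $r\ge1$ so that all functions in (1.1) depend only on $\eta_{-r},\dots,\eta_r$, and put $\ell_0=2r+1$.

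Let $\mu$ be the measure on height functions that is the product of $\nu$ and Lebesgue measure for $H(0)/\sqrt n$. Each involution $H\mapsto H^x$ preserves $\mu$. Given $H$ outside $\{x+1,\dots,x+\ell-1\}$, the block $(\eta_{x+1},\dots,\eta_{x+\ell})$ is uniform with a fixed particle number.

By (1.1), $\sum_x\beta_x(\eta_{x+1}-\eta_x)=0$. Hence $\mu$ and $\nu$ are invariant. For either measure,
$$\langle G,-\mathcal LG\rangle\ge c\,\mathcal E(G),\qquad \mathcal E(G):=n^2\sum_x\|\nabla_xG\|_2^2 .$$

**Logarithmic Sobolev inequality** (Yau [24]). Let $\pi$ be uniform on the configurations of $\{1,\dots,\ell\}$ with density $m$. Uniformly in $\ell$ and $m$,
$$\operatorname{Ent}_\pi(G^2)\le C\ell^2\sum_{y=1}^{\ell-1}\int(\nabla_yG)^2d\pi. \tag{2.1}$$
The same bound follows for $\operatorname{Var}_\pi G$.

**Sampling without replacement** (Hoeffding [11], Serfling [16]). The density $m'$ on $k$ given sites satisfies
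$$E_\pi e^{s(m'-m)}\le e^{s^2/(8k)}. \tag{2.2}$$
The corresponding maximal inequality and a union bound give, for $0<\delta\le1$,
$$\nu\Big(\max_{|y-y'|\le\delta}|h(y)-h(y')|>b\Big)\le C\delta^{-1}e^{-cb^2/\delta}. \tag{2.3}$$

**Equivalence of ensembles.** If $u$ depends on $\ell_0\le\ell$ sites, then
$$E_\pi u=\tilde u(m)-\frac{\chi(m)\tilde u''(m)}{2\ell}+O(\|u\|_\infty\ell^{-2}). \tag{2.4}$$
Indeed, a product of $k$ occupation variables has mean $\prod_{i<k}(\ell m-i)/(\ell-i)$.

**Dynamical estimates** (see [13, Appendix 1]). These require only invariance. A density $f_s$ relative to $\nu$ that evolves by the forward equation satisfies
$$\frac d{ds}\int f_s\log f_s\,d\nu\le-c\,\mathcal E(\sqrt{f_s}). \tag{2.5}$$
The Feynman–Kac bound is
$$\log\mathbb E_\nu e^{\int_0^tV_s(\eta(s))ds}\le\int_0^t\sup_{\|G\|_2=1}\Big\{\int V_sG^2d\nu-c\,\mathcal E(G)\Big\}ds. \tag{2.6}$$
Finally, suppose $V_s\in L^2(\mu)$ and $|\langle V_s,G\rangle_\mu|\le a\,\mathcal E(G)^{1/2}$ for all $s$ and $G$. Then the Kipnis–Varadhan bound holds:
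$$\mathbb E_\mu\Big(\int_0^tV_s(H_s)ds\Big)^2\le Cta^2. \tag{2.7}$$
The infinite mass of $\mu$ is harmless. With $G_s=\int_s^te^{(v-s)\mathcal L}V_v\,dv$, the left side equals $2\int\langle V_s,G_s\rangle ds$. Differentiating $\|G_s\|_2^2$ gives $c\int\mathcal E(G_s)ds\le\int\langle V_s,G_s\rangle ds$, and (2.7) follows by Cauchy–Schwarz.

## 3. The drift of an exponential functional

Fix $A\ge1$. Constants in this section may depend on $A$. Let $K\in\mathbb R$, $\kappa=K/\sqrt n$ and $\varphi\in C^\infty(\mathbb T)$ satisfy
$$|K|\ge1/A,\qquad|\kappa|\le1,\qquad\|\varphi'\|_\infty,\|\varphi''\|_\infty\le A|K|. \tag{3.1}$$
Put $y_x=x/n+\sqrt n\,j't$ and
$$W_x=e^{K(h(t,y_x)-\varphi(y_x))},\qquad F=\frac1n\sum_xW_x,\qquad V=(\partial_t+\mathcal L)F.$$
The weight $W_x$ depends only on $t$ and $H(x)$. The ratio $V/F$ depends only on $t$ and $\eta$.

Let $p_x=\varphi'(y_x)/\sqrt n$ and $q_x=\sqrt n\,(\varphi(y_{x+1})-\varphi(y_x))$. Then $|p_x|,|q_x|\le A|\kappa|$ and $q_x-p_x=O(|\kappa|^3)$. Also,
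$$W_{x+1}/W_x=e^{\kappa(\eta_{x+1}-\rho-q_x)}=:1+\kappa T_x. \tag{3.2}$$
Write $\Phi=\tilde g$ and $m_s=me^s/(1-m+me^s)$, so that $\partial_sm_s=\chi(m_s)$.

**Lemma 3.1.** We have $\Phi'=D$. Moreover, $V=K^2\sum_xW_xu^x$, where $u^x$ depends only on $t$ and $\eta_{x+1},\dots,\eta_{x+\ell_0}$, and $|u^x|\le C$. With $z=m_{\kappa/2}-\rho$ and $p=p_{x+r+1}$,
$$\begin{aligned}\tilde u^x(m)={}&K^{-1}\Big[j(\rho+z)-j-j'z+\frac{\kappa^2j''\chi^2}{24}\Big]\\&-(z-p)\Big[\Phi(\rho+z)-\Phi(\rho)+\frac{\kappa\chi D}2\Big]+O\big(|\kappa|(z^2+\kappa^2)\big).\end{aligned} \tag{3.3}$$

*Proof.* Let $J=[\alpha+n^{-1/2}\beta(\eta_1-\eta_0)](e^{\kappa(\eta_1-\eta_0)}-1)$. Then
$$(\partial_t+\mathcal L)W_x=W_x[n^2J_x-Kn(j+j'p_x)].$$
Summation by parts gives
$$\sum_xW_xT_x=0,\qquad\sum_xW_x(g_{x+1}-g_x)=-\kappa\sum_xW_xT_x(g_{x+1}-\Phi(\rho)).$$
Therefore $V=K^2\sum_xW_xU_x$, where
$$U_x=\frac{J_x-\kappa(g_{x+1}-g_x)}{\kappa^2}-T_x(g_{x+1}-\Phi(\rho))-\frac{j+j'(p_x+T_x)}K .$$
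By (1.1), $|U_x|\le C$. Move the weight to the left of the support by setting
$$\omega_x=W_x/W_{x-r-1}=1+O(|\kappa|),\qquad u^x=\omega_{x+r+1}U_{x+r+1}.$$

To compute the mean, translate so that the function is $\omega_0U_0$. Weighting the Bernoulli measure by $\omega_0$ changes the density on $\{-r,\dots,0\}$ from $m$ to $m_\kappa$. The required mean is thus $(1+O(|\kappa|))E_\Pi U_0$, where $\Pi$ is the product measure with density $m_\kappa$ on sites $\le0$ and density $m$ on sites $\ge1$.

For $y\ne0$, the function $g_{y+1}-g_y=\alpha_y(\eta_{y+1}-\eta_y)$ has $\Pi$-mean zero. Hence
$$E_\Pi g_0=\Phi(m_\kappa),\qquad E_\Pi g_1=\Phi(m),\qquad\Phi(m_\kappa)-\Phi(m)=(m_\kappa-m)E_\Pi\alpha .$$
Letting $\kappa\to0$ gives $\Phi'=D$. The same argument for $\beta$ gives
$$2(m_\kappa-m)E_\Pi\beta=\int_0^\kappa j(m_s)ds.$$
Since $m_\kappa(1-m)=e^\kappa m(1-m_\kappa)$, the terms containing $\alpha$ cancel in $E_\Pi J$. We obtain
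$$E_\Pi J=2n^{-1/2}(m_\kappa-m)E_\Pi\beta=n^{-1/2}\int_0^\kappa j(m_s)ds.$$

Put $\bar T=E_\Pi T_0$. The factor $1+\kappa T_0$ tilts site $1$ as well, so
$$E_\Pi[(1+\kappa T_0)g_1]=(1+\kappa\bar T)\Phi(m_\kappa).$$
Combining these identities gives the exact formula
$$E_\Pi U_0=K^{-1}\Big[\frac1\kappa\int_0^\kappa j(m_s)ds-j-j'(p+\bar T)\Big]-\bar T\,(\Phi(m_\kappa)-\Phi(\rho)).$$

Now $1+\kappa\bar T=\exp(\int_0^\kappa(m_s-\rho)ds-\kappa q_0)$. Expand around $s=\kappa/2$. Up to errors $O(|\kappa|(z^2+\kappa^2))$,
$$\bar T=z-p+\frac{\kappa^2\chi\chi'}{24},\qquad\frac1\kappa\int_0^\kappa j(m_s)ds=j(\rho+z)+\frac{\kappa^2(j''\chi^2+j'\chi\chi')}{24}. \tag{3.4}$$
Also $\Phi(m_\kappa)=\Phi(\rho+z)+\kappa\chi D/2+O(|\kappa z|+\kappa^2)$. Substitution proves (3.3). ∎

Take $A=1$. We have $\Phi'\ge\min\alpha>0$ and $|z-(m-\rho)|\le|\kappa|$. So (3.3) gives constants $K_0,\kappa_0,c_0,C_0>0$ such that, whenever $|K|\ge K_0$ and $|\kappa|\le\kappa_0$, each $u=u^x$ satisfies
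$$|u|\le C_0,\qquad-C_0\big((m-\rho)^2+\kappa^2\big)\le\tilde u(m)\le-c_0(m-\rho)^2+C_0\kappa^2 \tag{3.5}$$
for all $m\in[0,1]$.

## 4. A one-sided Boltzmann–Gibbs inequality

**Lemma 4.1.** Let $u$ be a function of $\eta_1,\dots,\eta_{\ell_0}$ satisfying (3.5), with $|\kappa|\le\kappa_0$ and $\kappa_0$ small. Let $\ell\ge\ell_0$, and let $\pi$ be as in (2.1), with density $m$. For every $G$,
$$\int uG^2d\pi\le\Big[\frac C\ell+C\kappa^2-c(m-\rho)^2\Big]\int G^2d\pi+C\ell^{3/2}\sum_{y=1}^{\ell-1}y^{-1/2}\int(\nabla_yG)^2d\pi .$$

*Proof.* Normalize $\int G^2d\pi=1$. Write $\langle v\rangle=\int vG^2d\pi$ and $d_y=\int(\nabla_yG)^2d\pi$.

The derivative $\tilde u''$ is bounded, and $\tilde u=O(\kappa^2)$ on $[\rho,\rho+|\kappa|]$. Taylor's formula therefore gives
$$|\tilde u'(v)|\le C(|v-\rho|+|\kappa|). \tag{4.1}$$

Define $L_0=\ell$ and $L_{k+1}=\max(\lceil L_k/2\rceil,\ell_0)$, stopping when $L_N=\ell_0$. Let $M_k$ be the density on $\{1,\dots,L_k\}$. Set
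$$\mathcal A_k=\sigma(\eta_y:y>L_k),\qquad\psi_k=E_\pi[u\mid\mathcal A_k],\qquad\psi_{N+1}=u.$$
The density $M_k$ is $\mathcal A_k$-measurable. By (2.4), $\psi_k=\tilde u(M_k)+O(1/L_k)$.

For $k<N$ put $X=\sqrt{L_k}(M_{k+1}-M_k)$. By (2.2), $E_\pi[e^{sX}\mid\mathcal A_k]\le e^{s^2/4}$. Moreover,
$$L_k(\psi_{k+1}-\psi_k)=\sqrt{L_k}\,\tilde u'(M_k)X+Y,$$
where $Y$ is conditionally centred and $|Y|\le C(1+X^2)$. By Cauchy–Schwarz, for all sufficiently small $\varepsilon>0$,
$$\log E_\pi\big[e^{\varepsilon L_k(\psi_{k+1}-\psi_k)}\mid\mathcal A_k\big]\le C\varepsilon^2\big(L_k\tilde u'(M_k)^2+1\big).$$
This also holds for $k=N$, where $L_N(u-\psi_N)$ is bounded and conditionally centred.

Apply the entropy inequality conditionally on $\mathcal A_k$, followed by (2.1) and (4.1):
$$\langle\psi_{k+1}-\psi_k\rangle\le\frac{CL_k}\varepsilon\sum_{y<L_k}d_y+C\varepsilon\Big(\langle(M_k-\rho)^2\rangle+\kappa^2+\frac1{L_k}\Big).$$
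By (3.5), $c_0(M_k-\rho)^2\le-\psi_k+C(\kappa^2+1/L_k)$. Hence
$$\langle\psi_{k+1}\rangle\le(1-C_1\varepsilon)\langle\psi_k\rangle+C\varepsilon\Big(\kappa^2+\frac1{L_k}\Big)+\frac{CL_k}\varepsilon\sum_{y<L_k}d_y .$$

Choose $\varepsilon=\varepsilon_k=\varepsilon_*(L_k/\ell)^{3/2}$, with $\varepsilon_*$ a small constant such that $C_1\sum_k\varepsilon_k\le1/2$. Iteration gives, for some $\vartheta\in[1/2,1]$,
$$\langle u\rangle\le\vartheta\psi_0+C\Big(\kappa^2+\frac1\ell\Big)+C\ell^{3/2}\sum_yd_y\sum_{k:L_k>y}L_k^{-1/2}.$$
The inner sum is at most $Cy^{-1/2}$. Also $\psi_0\le-c_0(m-\rho)^2+C(\kappa^2+1/\ell)$. This proves the lemma. ∎

## 5. The maximum principle

**Proposition 5.1.** After enlarging $K_0$, the following holds. Assume (3.1) with $A=1$, and let $R\ge|K|\ge K_0$ and $|\kappa|\le\kappa_0$. At every time, and for every function $G_0$ of $\eta$,
$$\int\frac VF\,G_0^2\,d\nu\le CK^2R^{-3}\mathcal E(G_0)+CK^4R^2\int G_0^2\,d\nu .$$

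*Proof.* Put $Q=n^{-1}\sum_xW_x^2$. We first show that every $G\in L^2(\mu)$ supported in $\{|\log F|\le1\}$ satisfies
$$\int(K^{-2}V+Q)G^2d\mu\le CR^{-3}\mathcal E(G)+CK^2R^2\int G^2d\mu. \tag{5.1}$$

*Step 1: choose the block length according to the weight.* For $w>0$ let
$$S_w=\{x:W_x>w\},\qquad L_w=\Big\lfloor\frac n{R(R+w)}\Big\rfloor,\qquad w_*=\Big(\frac n{\ell_0R}-R\Big)_+ .$$
By Lemma 3.1,
$$K^{-2}V=\int_0^\infty\sum_{x\in S_w}u^x\,dw.$$
The levels $w\ge w_*$ contribute at most $CnF\mathbf 1_B$, where $B=\{\max_xW_x>w_*\}$.

For $w<w_*$ we have $\ell_0\le L_w\le n/4$. For $L_w\le\ell<2L_w$, apply Lemma 4.1 to $u^x$ on the block $\{x+1,\dots,x+\ell\}$, conditionally on $H$ outside $\{x+1,\dots,x+\ell-1\}$. The indicator of $\{x\in S_w\}$ is fixed by this conditioning. The block density minus $\rho$ equals $(H(x+\ell)-H(x))/\ell$. Define
$$\Gamma_w=\frac1{L_w}\sum_{\ell=L_w}^{2L_w-1}\sum_{x\in S_w}\Big[\Big(\frac{H(x+\ell)-H(x)}\ell\Big)^2+\kappa^2\Big],\qquad\Gamma=\int_0^{w_*}\Gamma_w\,dw .$$
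Summing over $x$ and averaging over $\ell$ gives
$$\int\sum_{x\in S_w}u^xG^2d\mu\le\int\big[C|S_w|(L_w^{-1}+\kappa^2)-c\Gamma_w\big]G^2d\mu+C(L_w/n)^2\mathcal E(G).$$
Integrate over $w<w_*$, using $L_w^{-1}\le2R(R+w)/n$ and
$$\int_0^\infty|S_w|dw=nF,\qquad2\int_0^\infty w|S_w|dw=nQ,\qquad\int_0^\infty(L_w/n)^2dw\le R^{-3}.$$
Since $F\le e$ on the support of $G$, we get
$$\int(K^{-2}V+Q)G^2d\mu\le CR^{-3}\mathcal E(G)+\int\big[C(R^2+RQ+n\mathbf 1_B)-c\Gamma\big]G^2d\mu. \tag{5.2}$$
It remains to bound the bracket by $CK^2R^2$ when $F\le e$.

*Step 2: the event $B$.* By (3.2), $|\log(W_{x+1}/W_x)|\le2|\kappa|$. Thus $W\ge e^{-2}\max W$ on at least $\lfloor1/|\kappa|\rfloor$ sites, and $\max W\le C|K|\sqrt n$.

On $B$ it follows that $n/(\ell_0R)\le R+C|K|\sqrt n$. Hence $n\le CK^2R^2$ and $RQ\le eR\max W\le CK^2R^2$, as required.

*Step 3: a level-set inequality off $B$.* Let $8e\le w<w_*$, $L=L_w$ and $s=|S_w|$. Then $s\le en/w\le n/8$. Assume $s\ge1$ and put $N=\lceil2s/L\rceil$. Note that $2NL\le n$ and $NL\le Cn/w$.

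Run a random walk $X_0=x,X_1,\dots,X_N$ with independent steps uniform on $\{L,\dots,2L-1\}$. It does not complete a turn of the circle. It hits a given point $y>x$ with probability at most $1/L$. Indeed, it visits the window $\{y-2L+1,\dots,y-L\}$ at most once, and must then take one specified step.

The expected number of $i\in\{1,\dots,N\}$ with $X_i\in S_w$ is therefore at most $s/L\le N/2$. So the walk leaves $S_w$ with probability at least $1/2$. If $x\in S_{ew}$, then $\log W$ has dropped by at least $1$ at the first exit. By Cauchy–Schwarz,
$$\frac12\le N\sum_{i<N}E\Big[\mathbf 1_{\{X_i\in S_w\}}\log^2\frac{W_{X_{i+1}}}{W_{X_i}}\Big].$$
Sum over $x\in S_{ew}$, and extend the sum on the right to all $x\in\mathbb Z_n$. Counting measure is invariant for the walk, and (3.2) gives
$$\log^2\frac{W_{x+\ell}}{W_x}\le2\kappa^2\ell^2\Big[\Big(\frac{H(x+\ell)-H(x)}\ell\Big)^2+\kappa^2\Big].$$
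We conclude that
$$|S_{ew}|\le16\kappa^2(NL)^2\Gamma_w\le CnK^2w^{-2}\Gamma_w .$$

The resulting bound on $|S_{ew}|$ is trivial if $s=0$. Off $B$, the set $S_{ew}$ is empty for $w\ge w_*$. Splitting the integral for $Q$ at $ew_1$ therefore gives
$$Q\le Cw_1+CK^2\Gamma/w_1\qquad\text{for every }w_1\ge8e.$$
Take $w_1$ to be a large constant times $K^2R$. The term $-c\Gamma$ in (5.2) then absorbs the second contribution, and (5.1) follows.

*Step 4: remove the additive constant in $H$.* Apply (5.1) to $G=G_0(\eta)\zeta(\log F)$, where $\zeta(s)=(1-|s|)_+$. Given $\eta$, the variable $\log F$ is distributed under $\mu$ as $|K|^{-1}$ times Lebesgue measure. Also $|\nabla_x\log F|\le C|\kappa|W_x/(nF)$, so
$$n^2\sum_x(\nabla_x\zeta(\log F))^2\le CK^2\frac Q{F^2}\mathbf 1_{\{|\log F|\le2\}} .$$
Both $V/F$ and $Q/F^2$ are functions of $\eta$. Put $c_k=\int e^{ks}\zeta(s)^2ds$ for $k=1,2$. Integrating out $\log F$ gives
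$$\int\Big(\frac{c_1V}{K^2F}+\frac{c_2Q}{F^2}\Big)G_0^2d\nu\le CR^{-3}\Big(\mathcal E(G_0)+K^2\int\frac Q{F^2}G_0^2d\nu\Big)+CK^2R^2\int G_0^2d\nu .$$
For large $K_0$ we have $CK^2R^{-3}\le c_2$, so the terms containing $Q$ can be dropped. ∎

Call an event $\mathcal G$ **$\tau$-regular at time $s$** if it is determined by the process up to time $s$ and
$$\mathbb P(\mathcal G,\ \eta(s)\in\cdot\,)\le\exp(\tau^{-5/4})\,\nu .$$
By invariance of $\nu$, it is then $\tau$-regular at all later times.

**Proposition 5.2 (maximum principle).** There is $\tau_0>0$ such that the following holds for $n^{-10}\le\tau\le\tau_0$. Let $\mathcal G$ be $\tau$-regular at time $s$, let $t\in[s,s+\tau]$, and let $\|\varphi'\|_\infty,\|\varphi''\|_\infty\le\tau^{-1/100}$. For each sign,
$$\mathbb P\Big(\mathcal G,\ \max_{\mathbb T}\pm(h(t)-\varphi)>\max_{\mathbb T}\pm(h(s)-\varphi)+\tau^{1/200}\Big)\le\tau^3 .$$

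*Proof.* Take $K=\pm\tau^{-1/100}$ and $R=\tau^{-12/25}$. Then $|\kappa|\le n^{-2/5}$ and $\tau K^4R^2=1$. Apply (2.6) to $\gamma V/F$, with $\gamma=cR^3/K^2=c\tau^{-71/50}$. Proposition 5.1 and Markov's inequality give
$$\mathbb P_\nu\Big(\int_s^t\frac VF>C\Big)\le\exp(-c\tau^{-71/50}).$$
By (2.3), outside a set of $\nu$-measure at most $C\tau^{-2}\exp(-c\tau^{-99/50})$,
$$|h(t,y)-h(t,y')|\le1/|K|\quad\text{whenever }|y-y'|\le\tau^2. \tag{5.3}$$
Both $71/50$ and $99/50$ exceed $5/4$. By regularity and the Markov property, each of these two exceptional events meets $\mathcal G$ in probability at most $\tau^4$.

The process $(F_t/F_s)\exp(-\int_s^tV/F)$ is a positive martingale of mean one. It exceeds $\tau^{-4}$ at time $t$ with probability at most $\tau^4$. Outside the three exceptional events, therefore, $F_t\le C\tau^{-4}F_s$.

We always have $F_s\le\exp(\max K(h(s)-\varphi))$. Under (5.3), at least $n\tau^2$ sites have weight comparable to the largest weight at time $t$. Thus
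$$F_t\ge c\tau^2\exp(\max K(h(t)-\varphi)).$$
The maximum of $\pm(h-\varphi)$ has increased by at most $(C+6\log(1/\tau))/|K|$. This is at most $\tau^{1/200}$ for small $\tau$. ∎

## 6. The initial layer

### 6.1 Entropy smoothing

**Proposition 6.1.** For every $M$ and all sufficiently small $t$, depending on $M$, the following holds. Suppose $\mathcal G$ is $t$-regular at time $t$, and
$$\mathbb P(\mathcal G,\ \operatorname{osc}h(s)>M)\le2t^3\quad\text{for every }s\in[t,2t].$$
Then some $\mathcal G'\subset\mathcal G$ is $2t$-regular at time $2t$ and satisfies $\mathbb P(\mathcal G\setminus\mathcal G')\le Ct^{1/8}$.

*Proof.* If $(2t)^{-5/4}\ge n$, take $\mathcal G'=\mathcal G$, since every configuration has $\nu$-mass at least $2^{-n}$. Otherwise set $N=\lceil t^{-9/16}\rceil\le Cn^{9/20}$.

Let $f_s$ be the density of $\mathbb P(\mathcal G,\eta(s)\in\cdot)$. We have $\int f_t\log f_t\,d\nu\le t^{-5/4}$ and $\int f_{2t}\log f_{2t}\,d\nu\ge-1$. By (2.5), there is a deterministic $s\in[t,2t]$ such that $f=f_s$ satisfies
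$$\mathcal E(\sqrt f)\le Ct^{-9/4}.$$

We use two interlaced coarse-grainings. Put $z_i=\lfloor in/(2N)\rfloor$ and
$$X=(H(z_{2i})-H(0))_{1\le i<N},\qquad Y=(H(z_{2i+1})-H(0))_{0\le i<N}.$$
Write $f_X=E_\nu[f\mid X]$ and $f_Y=E_\nu[f\mid Y]$.

Given $X$, the measure $\nu$ is a product of uniform measures on blocks of length at most $2n/N$. Tensorizing (2.1) gives
$$\int f\log(f/f_X)\,d\nu\le CN^{-2}\mathcal E(\sqrt f)\le Ct^{-9/8}.$$
The negative part of the integrand has integral at most $1$. The same statements hold for $Y$. With $b=t^{-5/4}/10$, Markov's inequality yields
$$\int f\,\mathbf 1_{\{f>e^bf_X\text{ or }f>e^bf_Y\}}\,d\nu\le Ct^{1/8}. \tag{6.1}$$

Next we claim that, for values of $(X,Y)$ compatible with $\operatorname{osc}h\le M$,
$$\frac{\nu(X,Y)}{\nu(X)\nu(Y)}\le e^{C(1+M^2)N^2}. \tag{6.2}$$
By Stirling's formula, the Binomial$(L,\rho)$ probability of any $k\in\{0,\dots,L\}$ lies between
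$$cL^{-1/2}e^{-C(k-\rho L)^2/L}\quad\text{and}\quad CL^{-1/2}.$$
Each probability in (6.2) is a product of such terms, divided by the Binomial$(n,\rho)$ probability of $n\rho$. The numerator has $2N$ blocks, and the two factors in the denominator have $N$ and $N+1$. All block lengths are comparable to $n/N$, and $|k-\rho L|\le M\sqrt n$ in each block. The ratio is thus at most $C^Nn^{-1/2}(n/N)^{1/2}e^{CM^2N^2}$. This proves (6.2).

Let $S=\{\operatorname{osc}h\le M,\ f\le e^bf_Y\}$ and $\hat f=E_\nu[f\mathbf 1_S\mid X]$. By (6.2) and $\int f_Y\,d\nu\le1$,
$$\hat f\le e^{b+C(1+M^2)N^2}.$$
Moreover,
$$\int f\,\mathbf 1_S\mathbf 1_{\{f_X>e^b\hat f\}}\,d\nu=\int\hat f\,\mathbf 1_{\{f_X>e^b\hat f\}}\,d\nu\le e^{-b}. \tag{6.3}$$
On $S'=S\cap\{f\le e^bf_X\}\cap\{f_X\le e^b\hat f\}$ we have, for small $t$,
$$\log f\le3b+C(1+M^2)t^{-9/8}\le(2t)^{-5/4}.$$
Take $\mathcal G'=\mathcal G\cap\{\eta(s)\in S'\}$. The hypothesis, (6.1) and (6.3) bound the lost probability by $Ct^{1/8}$. ∎

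### 6.2 Iteration

A dyadic time means a number $2^{-k}$. Let $t_n$ be the smallest dyadic time that is at least $n^{-10}$.

**Proposition 6.2.** Fix $\varphi\in C^\infty(\mathbb T)$ and $a>0$, and suppose $\|h(0)-\varphi\|_\infty\le a$. There are $t_0=t_0(\varphi,a)>0$ and events $\mathcal G_t$, indexed by dyadic $t\in[t_n,t_0]$ and decreasing as $t$ increases, such that:

1. $\mathcal G_t$ is $t$-regular at time $t$;
2. $\mathbb P(\mathcal G_t^c)\le Ct^{1/8}$;
3. $\|h(t)-\varphi\|_\infty\le a+Ct^{1/200}$ on $\mathcal G_t$.

*Proof.* The whole probability space is $t_n$-regular at time $0$, because $t_n^{-5/4}\ge n$. Proposition 5.2, with both signs, gives $\mathcal G_{t_n}$.

Suppose $\mathcal G_t$ has been constructed. Apply Proposition 5.2 from time $t$ with $\tau=t$. If $t_0$ is small, this verifies the hypothesis of Proposition 6.1 with $M=\operatorname{osc}\varphi+2a+2$. Define $\mathcal G_{2t}$ as the intersection of the resulting event $\mathcal G'$ with
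$$\big\{\|h(2t)-\varphi\|_\infty\le\|h(t)-\varphi\|_\infty+t^{1/200}\big\}.$$
This step loses probability at most $Ct^{1/8}$ and adds at most $t^{1/200}$ to the distance. Both errors form geometric series, so the constants in (2) and (3) are uniform. ∎

**Proof of Theorem 2.** Subtract a constant from $H_0$, and apply Proposition 6.2 with $\varphi=0$ and $a=M$. For $t\ge t_n$, use $\mathcal G_{t'}$ with $t'\in(t/2,t]$ dyadic, and note that $2^{5/4}<3$. For $t<t_n$, the claim follows from $\nu(\eta)\ge2^{-n}$. ∎

### 6.3 The initial trace and tightness

From now on assume the hypotheses of Theorem 1.

**Proposition 6.3.** The sequence $h^n$ is tight. Every limit point is continuous on $[0,T]\times\mathbb T$ and equals $h_0$ at time zero.

*Proof.* The total jump rate is $O(n^3)$. With probability $1-O(n^{-4})$, no interval $[kt_n,(k+1)t_n]$ meeting $[0,T]$ contains two jumps. A jump changes $h$ by at most $n^{-1/2}$, and between jumps $|\partial_th|\le Cn$. It therefore suffices to control times in $t_n\mathbb N$.

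*Near zero.* Given $a>0$, choose a smooth $\varphi$ with $\|h_0-\varphi\|_\infty<a$, and a small dyadic time $\delta$. Use the events of Proposition 6.2.

Consider the intervals $[i\tau,(i+1)\tau]\subset[0,\delta]$ with $i\ge1$ and $\tau\ge t_n$ dyadic. The event $\mathcal G_\tau\supset\mathcal G_\delta$ is $\tau$-regular at time $i\tau$. So Proposition 5.2 applies to each interval. The total probability of failure on $\mathcal G_\delta$ is at most $\sum_{\tau\le\delta}2\tau^2\le C\delta^2$.

The binary expansion of $s\in t_n\mathbb N\cap(0,\delta]$ divides $[0,s]$ into an initial interval $[0,\tau]$ followed by intervals of the above form with distinct lengths. The initial interval is covered by Proposition 6.2(3). Hence, with probability at least $1-C\delta^{1/8}$,
$$\max_{s\in t_n\mathbb N\cap[0,\delta]}\|h(s)-h_0\|_\infty\le2a+C\delta^{1/200}. \tag{6.4}$$

*Away from zero.* Keep $\delta$ fixed. Let $s\ge\delta$, and let $\tau\ge t_n$ be dyadic and small in terms of $\delta$.

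By (2.3), the $1/3$-Hölder seminorm of $h$ has Gaussian tails under $\nu$. On $\mathcal G_\delta$, it is therefore at most $\Lambda=\log(1/\tau)$ at both times $s$ and $s+\tau$, except with probability $\tau^2$.

For $z\in\tau\mathbb Z/\mathbb Z$, put
$$\varphi_z(y)=\tau^{-1/100}\,\frac{1-\cos2\pi(y-z)}{4\pi^2}.$$
Apply Proposition 5.2 with the sign $+$ to $\varphi_z$, and with the sign $-$ to $-\varphi_z$. Except with a further probability $2\tau^2$, all these $z$ satisfy
$$|h(s+\tau,z)-h(s,z)|\le\sup_{v\ge0}\big(\Lambda v^{1/3}-c\tau^{-1/100}v^2\big)+\tau^{1/200}\le C\Lambda^{6/5}\tau^{1/500}.$$
The two Hölder bounds extend this estimate to all points of $\mathbb T$. Thus
$$\mathbb P\big(\mathcal G_\delta,\ \|h(s+\tau)-h(s)\|_\infty>\tau^{1/600}\big)\le3\tau^2 .$$

There are $O(1/\tau)$ dyadic intervals of length $\tau$ in $[\delta,T+1]$, so these probabilities are summable over all scales. Dyadic chaining gives a modulus of continuity in time on $[\delta,T]$, in probability on $\mathcal G_\delta$. A modulus in space follows from (2.3) at finitely many times.

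Combine this with (6.4), where $a$ and then $\delta$ can be taken arbitrarily small. We obtain asymptotic equicontinuity in probability on $[0,T]\times\mathbb T$. Since $h^n(0)\to h_0$, the proposition follows. ∎

## 7. The martingale problem at positive times

**Lemma 7.1.** Let $K=K_n$ be bounded, with $K=0$ allowed. Let $v^x$ be uniformly bounded functions of time and $\eta_{x+1},\dots,\eta_{x+\ell_0}$. Suppose that, uniformly in $x$ and time,
$$n|\tilde v^x(\rho)|+\sqrt n\,|(\tilde v^x)'(\rho)|+|(\tilde v^x)''(\rho)|\le\varepsilon_n\to0. \tag{7.1}$$
Then, for $0<\delta<t\le T$,
$$\int_\delta^t\sum_xe^{Kh(s,y_x)}v^x\,ds\longrightarrow0\quad\text{in probability}.$$

*Proof.* Add to $h$ an independent constant, uniform on $[0,1]$. This multiplies the integral by a factor bounded above and below.

By Proposition 6.2, after discarding an event of arbitrarily small probability, the law of the shifted $H_\delta$ has a density relative to $\mu$ that is bounded uniformly in $n$. By tightness, we may also replace the weight by
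$$\Theta_x=e^{Kh(s,y_x)}\mathbf 1_{\{|h(s,y_x)|\le M\}}$$
with $M$ large. It suffices to prove convergence in $L^2(\mathbb P_\mu)$ for this weight. Constants below may depend on $M$.

For $\ell_0\le\ell\le n$, let $\psi_\ell^x$ be the conditional mean of $v^x$ given $H$ outside $\{x+1,\dots,x+\ell-1\}$. By Taylor's formula, (7.1), (2.4) and (2.2),
$$\|\Theta_x\psi^x_\ell\|_{L^2(\mu)}\le C(\ell^{-3/2}+\varepsilon_n/\ell).$$
In particular, $\sum_x\Theta_x\psi_n^x\to0$ in $L^2(\mu)$.

Decompose $v^x-\psi_n^x$ along the scales of Lemma 4.1, starting from $L_0=n$. The increment $\Delta^x$ at scale $\ell$ has conditional mean zero in its block, and $\Theta_x$ is fixed by the conditioning. The displayed $L^2$ bound also holds for $\Theta_x\Delta^x$. The Poincaré form of (2.1) and Cauchy–Schwarz give
$$\begin{aligned}\Big|\Big\langle\sum_x\Theta_x\Delta^x,G\Big\rangle_\mu\Big|&\le C(\ell^{-1/2}+\varepsilon_n)\sum_x\Big(\sum_{y=1}^{\ell-1}\|\nabla_{x+y}G\|_2^2\Big)^{1/2}\\&\le C\big(n^{-1/2}+\varepsilon_n\sqrt{\ell/n}\big)\mathcal E(G)^{1/2}.\end{aligned}$$
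The sum of these coefficients over all scales is $O(n^{-1/2}\log n+\varepsilon_n)$. Now apply (2.7). ∎

**Proof of Theorem 1.**

*The drift when $\theta\ne0$.* Take $K=j''/(2D)$, which tends to $\theta$. For a smooth $\psi>0$ set $\varphi=-K^{-1}\log\psi$. Then (3.1) holds for some fixed $A$, and
$$F=\frac1n\sum_x\psi(y_x)e^{Kh(t,y_x)}.$$
For this value of $K$, the terms in $z^2$ cancel in (3.3). What remains is
$$\tilde u^x(m)=D\Big[\frac{\kappa^2\chi^2}{12}+p^2+\Big(p-\frac{\kappa\chi}2\Big)(z-p)\Big]+O(|z|^3+|\kappa|^3).$$
Put $b_x=p_x-\kappa\chi/2$ and
$$U'_x=U_x-D\Big[\frac{\kappa^2\chi^2}{12}+p_x^2+b_{x+1}T_x\Big].$$
Move the weight to the left as in Lemma 3.1. This writes $\sum_xW_xU_x'$ as $\sum_xe^{Kh(t,y_x)}v^x$, with $v^x$ bounded. By (3.4),
$$|\tilde v^x(m)|\le C(|m-\rho|^3+n^{-3/2}).$$
The functions $\tilde v^x$ are polynomials of bounded degree. Rescaling $m=\rho+s/\sqrt n$ therefore gives (7.1) with $\varepsilon_n=Cn^{-1/2}$.

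Telescoping $b_{x+1}W_{x+1}-b_xW_x$ gives
$$\sum_xW_xb_{x+1}T_x=-\sum_xW_x\frac{p_{x+1}-p_x}\kappa=-\frac1{Kn}\sum_xW_x\varphi''(y_x)+O(F/n).$$
Since $\psi''=(K^2\varphi'^2-K\varphi'')\psi$, we obtain
$$V=\frac Dn\sum_x\Big(\psi''+\frac{K^4\chi^2}{12}\psi\Big)(y_x)\,e^{Kh(t,y_x)}+K^2\sum_xe^{Kh(t,y_x)}v^x+O(F/n).$$
By Lemma 7.1 and tightness, the last two terms vanish in probability after integration over $[\delta,t]$. By linearity, this identification of the drift extends to every smooth $\psi$.

*The bracket.* The Dynkin martingale of $F$ has predictable bracket with time derivative
$$\frac{K^2}n\sum_x\psi(y_x)^2e^{2Kh(t,y_x)}\alpha_x(\eta_{x+1}-\eta_x)^2\,\big(1+O(n^{-1/2})\big).$$
Under $\nu$, the law of large numbers shows that
$$\frac1n\sum_x\alpha_x(\eta_{x+1}-\eta_x)^2\delta_{y_x}\longrightarrow2\chi_*D_*\,dy$$
weakly in probability. By Theorem 2, the same holds for our process at every positive time. Equicontinuity of $h^n$ and bounded convergence in time then identify the limiting bracket.

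*Passage to the limit.* Let $h$ now denote a limit point, and put
$$Z=\exp\big(\theta h-D_*\theta^4\chi_*^2t/12\big).$$
Stop the processes when their uniform norm first exceeds $M$. For all but countably many $M$, stopping is almost surely continuous at the limit. The stopped martingales have bounded brackets and jumps $O(n^{-3/2})$. Their fourth moments are therefore uniformly bounded, and the martingale identities pass to the limit.

It follows that, for every $\delta>0$ and smooth $\psi$,
$$\langle Z_t,\psi\rangle-\langle Z_\delta,\psi\rangle-D_*\int_\delta^t\langle Z_s,\psi''\rangle ds,\qquad t\ge\delta,$$
is a continuous local martingale with bracket
$$2\chi_*D_*\theta^2\int_\delta^t\langle Z_s^2,\psi^2\rangle ds.$$
By Proposition 6.3, $Z$ is continuous up to time zero and $Z_0=e^{\theta h_0}$. We may therefore let $\delta\downarrow0$.

This is the martingale problem for the stochastic heat equation in Theorem 1. Every continuous solution of it is a mild solution driven by a white noise, possibly on an enlarged probability space [14, 17]. Mild solutions with Lipschitz noise coefficient are unique in law [17, 18]. This proves the theorem when $\theta\ne0$.

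*The case $\theta=0$.* Put $\psi_x=\psi(y_x)$ and use the linear functional $n^{-1}\sum_x\psi_xh^n(t,y_x)$. Summation by parts shows that its drift is
$$\frac Dn\sum_x\psi''(y_x)h^n(t,y_x)+\sum_xv^{x-r-1}+O(n^{-1/2}\|h^n(t)\|_\infty),$$
where
$$\begin{aligned}v^{x-r-1}={}&\psi_x\big[\beta_x(\eta_{x+1}-\eta_x)^2-j-j'(\eta_x-\rho)\big]\\&-\sqrt n\,(\psi_x-\psi_{x-1})\big[g_x-\Phi(\rho)-D(\eta_x-\rho)\big].\end{aligned}$$
Here $j'$ and $D$ are constants multiplying $\eta_x-\rho$. The Bernoulli mean of this function and its first derivative vanish at $\rho$. Its second derivative there is $\psi_xj''(\rho_n)+O(n^{-1/2})$, which tends to zero. Lemma 7.1 applies with $K=0$.

The bracket has time derivative
$$\frac1n\sum_x\psi_x^2\alpha_x(\eta_{x+1}-\eta_x)^2\,(1+o(1)).$$
The preceding limiting argument gives the martingale problem for the additive stochastic heat equation, with bracket $2\chi_*D_*t\|\psi\|_2^2$ and initial condition $h_0$. Its solution is unique in law. ∎
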